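\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\dv}{div}

\title{The Stokes corner and wave breaking for steady waves with arbitrary vorticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study global branches of two-dimensional Stokes waves with vorticity on water of finite depth. For an arbitrary vorticity and every Bernoulli constant that admits a subcritical stream, we prove that the branch has a non-trivial limiting wave, smooth away from its crests. A stagnant crest is always a corner of exactly 120 degrees, so horizontally flat stagnation never occurs. We then show that the wave breaking alternative in the theorem of Kozlov and Lokharu cannot be removed: for a thin adverse shear layer, however small its total vorticity, the branch ends at a smooth wave with a vertical tangent and no stagnation points. Finally, for every non-negative vorticity we construct highest Stokes waves of every wavelength and a highest solitary wave.
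\end{abstract}

\maketitle

\section{Introduction}

A steady gravity wave is called highest, or extreme, if the fluid at its crests is at rest relative to the wave. Stokes \cite{Stokes} predicted that the profile of such a wave has a corner of $120^\circ$. For irrotational flows this is classical. Keady and Norbury \cite{KN} found waves arbitrarily close to stagnation, Toland \cite{Toland} and McLeod \cite{McLeod} passed to the limit, and Amick and Toland \cite{AT} treated solitary waves. The angle was determined by Amick, Fraenkel and Toland \cite{AFT} and by Plotnikov \cite{Plotnikov}.

For flows with vorticity, Constantin and Strauss \cite{CS} obtained continua of periodic waves along which the relative horizontal velocity has no positive lower bound. Varvaruca \cite{V09} found weak extreme limits for a class of favourable vorticities, without excluding that these limits are laminar. He also proved that a symmetric monotone profile has either a corner of $120^\circ$ or a horizontal tangent at a stagnation point. Varvaruca and Weiss \cite{VW} removed the symmetry assumption. They excluded the flat case when the vorticity is adverse near the surface or vanishes there at least linearly, and Du and Yang \cite{DY} recently allowed a logarithmic correction to the latter condition. These results do not cover a vorticity that is strictly favourable at the surface, for which laminar flows with a stagnant surface do exist.

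Our starting point is the work of Kozlov and Lokharu \cite{KL}, who fixed the Bernoulli constant and let the wavelength vary. (Statement numbers refer to the arXiv version of that paper.) When the Bernoulli constant is less than the maximal depth of a laminar flow, they obtained a curve of Stokes waves along which the crest approaches stagnation, the wavelength becomes infinite, or the slope becomes infinite. The last possibility is called wave breaking. For non-negative vorticity they excluded breaking before stagnation and obtained a limiting wave, with an angle of either $120^\circ$ or $180^\circ$ at a stagnant crest. They also conjectured that a highest solitary wave exists for every non-negative vorticity.

Breaking is known not to occur in several situations. Slope bounds were proved by Strauss and Wheeler \cite{SW} for favourable vorticity and by So and Strauss \cite{SS} for small adverse vorticity. Lokharu and Wheeler \cite{LW} showed that for strong constant adverse vorticity neither an extreme nor an overhanging wave can form before a stagnation point appears on the bottom. Overhanging waves with constant vorticity have been constructed in \cite{HW,DDMW,CH}, in formulations that allow critical layers. This leaves open whether a unidirectional wave can break while the flow stays away from stagnation.

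In this paper we settle both the question of the angle and the question of breaking. Theorem \ref{thm:main} extends the curve of \cite{KL} to all Bernoulli constants that admit a subcritical stream. For an arbitrary vorticity it provides a non-trivial limiting wave and shows that the angle at a stagnant crest is $120^\circ$. The same angle is obtained for every extreme Stokes wave in Corollary \ref{cor:stokes}. Theorem \ref{thm:break} shows that breaking does occur. Theorem \ref{thm:fav} gives highest waves of every wavelength for non-negative vorticity, including the solitary wave conjectured in \cite{KL}.

Our main tool is the equation $\dv(|\nabla\psi|^2\nabla\theta)=0$ for the inclination $\theta$ of the streamlines. This equation and its conjugate, which governs the pressure, have been used for rigidity of steady Euler flows in fixed domains; see \cite{HN,GXX,GLXX}. On the free surface $\theta$ satisfies a Steklov condition, which gives a rotational analogue of Nekrasov's equation. Since $\theta$ has one sign on a half-period, it is a first eigenfunction, and the resulting inequality excludes flat stagnation. Since $\theta$ is bounded, the pressure satisfies an energy estimate that involves no bound for the slope. This leads to compactness and to the example of breaking. We also use a known maximum principle for the pressure \cite{V08,V09,KL} and the monotonicity formula of \cite{VW}.

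\section{Statement of the problem}

We use units in which gravity and the mass flux equal one. The stream function $\psi$ and the surface profile $\eta$ solve
\begin{subequations}\label{sys}
\begin{alignat}{2}
\Delta\psi+\omega(\psi)&=0&\qquad&\text{in } D=\{0<y<\eta(x)\},\label{sys:a}\\
\tfrac12|\nabla\psi|^2+y=r,\quad \psi&=1&&\text{on } \Sigma=\{y=\eta(x)\},\label{sys:b}\\
\psi&=0&&\text{on } y=0.
\end{alignat}
\end{subequations}
Here $r$ is the Bernoulli constant and $\omega\in C^{1,\gamma}([0,1])$, $0<\gamma<1$, is the vorticity function. It is favourable where positive and adverse where negative. We put $\Omega(p)=\int_0^p\omega$.

A solution is \emph{regular} if $\psi$ and $\eta$ are of class $C^{2,\gamma}$ and $\psi_y>0$ in $\overline D$. By elliptic regularity they are then of class $C^{3,\gamma}$. A \emph{Stokes wave} is a regular solution that is even and $\Lambda$-periodic in $x$, with $\eta'<0$ on $(0,\Lambda/2)$. We write $\hat\eta$ and $\check\eta$ for the heights of its crests and troughs.

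\subsection{Partial hodograph transform}

Let $k=2\pi/\Lambda$, $\xi=kx$, $p=\psi$ and $y=h(\xi,p)$. As in \cite{CS,KL}, regular periodic solutions correspond to $2\pi$-periodic functions $h$ on $\R\times[0,1]$ with $h_p>0$ such that
\begin{equation}\label{sys:h}
\begin{gathered}
\Big(\frac{1+k^2h_\xi^2}{2h_p^2}+\Omega\Big)_p-k^2\Big(\frac{h_\xi}{h_p}\Big)_\xi=0\quad\text{for } 0<p<1,\\
\frac{1+k^2h_\xi^2}{2h_p^2}+h=r\quad\text{on } p=1,\qquad h=0\quad\text{on } p=0.
\end{gathered}
\end{equation}

\subsection{Stream solutions}

Solutions independent of $x$ are called streams. The regular ones are parametrized by the speed $s>s_0=(2\max\Omega)^{1/2}$ at the bottom. Put
\[
a(p;s)=\sqrt{s^2-2\Omega(p)},\quad H(p;s)=\int_0^p\frac{dp'}{a(p';s)},\quad d(s)=H(1;s),\quad R(s)=\tfrac12s^2-\Omega(1)+d(s).
\]
The stream $h=H(\cdot\,;s)$ has depth $d(s)$ and Bernoulli constant $R(s)$, and we denote its stream function by $U(y;s)$. The limits of $d$ and $R$ as $s\to s_0$ are denoted by $d_0=d(s_0)$ and $R_0=R(s_0)$. They may be infinite. We have $d_0\le R_0$, with equality if $\omega\ge0$.

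The function $R$ decreases to its minimum $R_c=R(s_c)$ and then increases, where $s_c$ is determined by $\int_0^1a^{-3}\,dp=1$. For $r\in(R_c,R_0)$ the equation $R(s)=r$ has two roots $s_-<s_c<s_+$. They give the subcritical and the supercritical stream, with depths $d_+=d(s_-)$ and $d_-=d(s_+)$.

Degenerate streams may arise as limits. Let $U$ be a non-decreasing solution of $U''+\omega(U)=0$ with $U(0)=0$ and $U(d)=1$. Then $U'$ solves a linear equation of second order and cannot have a double zero. Hence $U'>0$ on $(0,d)$, and
\begin{equation}\label{degstream}
s:=U'(0)\ge s_0,\qquad d=d(s),\qquad \tfrac12U'(d)^2+d=R(s).
\end{equation}

We need two known consequences of the maximum principle and the Hopf lemma for $h-H$. First, by \cite{KKL}, every regular periodic solution other than a stream has $r>R_c$, and if $r<R_0$, then
\begin{equation}\label{depths}
\check\eta\ge d_-,\qquad \hat\eta>d_+.
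\end{equation}
Second, if $\hat\eta=d(s)$ with $s>s_0$, then $h\le H(\cdot\,;s)$; see \cite[Proposition 3.1]{KL}. Thus
\begin{equation}\label{compare}
\psi\ge U(\cdot\,;s)\ \text{ in } D,\qquad \psi_y(x,0)\ge s.
\end{equation}

\subsection{Limiting waves}

For a Stokes wave let $D^+$ be the part of $D$ in the strip $0<x<\Lambda/2$, and let $\Sigma^+$ be the arc of $\Sigma$ from the crest $(0,\hat\eta)$ to the next trough. We parametrize $\Sigma^+$ by $x+\hat\eta-y$, so that both coordinates are monotone $1$-Lipschitz functions of the parameter. We extend $\psi$ by $1$ above $\Sigma$.

A sequence of Stokes waves \emph{converges} if $r_j\to r<\infty$, $\Lambda_j\to\Lambda\in(0,\infty]$, and the arcs $\Sigma_j^+$ and the functions $\psi_j$ converge locally uniformly. The limit is called a \emph{limiting wave}, and we keep the same notation for it. Its surface $\Sigma$ is obtained from the limiting arc by reflection and periodicity, and $D$ is the region between the bottom and $\Sigma$. Note that $\Sigma$ may have vertical tangents.

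\subsection{Statements of main results}

\begin{theorem}[Arbitrary vorticity]\label{thm:main}
Let $\omega\in C^{1,\gamma}([0,1])$ and $r\in(R_c,R_0)$. There is a curve $\mathcal C(t)=(h(t),k(t))$, $t\ge0$, of solutions of \eqref{sys:h}, continuous with values in $C^{2,\gamma}\times(0,\infty)$, such that
\begin{itemize}
\item[(i)] $\mathcal C(0)$ is the subcritical stream;
\item[(ii)] $\mathcal C(t)$ is a Stokes wave for every $t>0$;
\item[(iii)] the curve has a real analytic reparametrization near each of its points.
\end{itemize}
Every sequence $t_j\to\infty$ has a subsequence along which these waves converge. The limiting wave is not a stream. It solves \eqref{sys} with $\psi\in C^1(\overline D)$ and $\psi_y>0$ in $D$. Only its crests can lie on the line $y=r$, and below this line $\Sigma$ and $\psi$ are locally of class $C^{3,\gamma}$. If $\Lambda=\infty$, it tends to the supercritical stream as $|x|\to\infty$. At least one of the following holds:
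\begin{itemize}
\item[(I)] $\Lambda<\infty$ and $\hat\eta=r$ (highest Stokes wave);
\item[(II)] $\Lambda=\infty$ and the wave is regular (solitary wave);
\item[(III)] $\Lambda=\infty$ and $\hat\eta=r$ (highest solitary wave);
\item[(IV)] $\Sigma$ has a vertical tangent at a point where $\nabla\psi\ne0$ (breaking);
\item[(V)] $\nabla\psi=0$ on the bottom below each crest, which is possible only if $r\ge d_0$.
\end{itemize}
In cases \textup{(I)} and \textup{(III)} the surface is a graph near the crest and forms a corner of $120^\circ$:
\begin{equation}\label{corner}
\lim_{x\to0\pm}\eta'(x)=\mp\frac1{\sqrt3}.
\end{equation}
\end{theorem}

For $r<d_0$ the existence of the curve is \cite[Theorem 2.1]{KL}. The last assertion holds for extreme Stokes waves in general, whether or not they are known to be limits.

\begin{corollary}[Stokes conjecture with vorticity]\label{cor:stokes}
Let $\omega\in C^{1,\gamma}([0,1])$. Let $(\psi,\eta)$ be an even $\Lambda$-periodic solution of \eqref{sys} with $\eta$ continuous, $\eta(0)=r$ and $\psi\in C^1(\overline D)$. Assume that it is regular away from the crests and that $\eta'<0$ on $(0,\Lambda/2)$. Then \eqref{corner} holds.
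\end{corollary}

One would like to delete (IV) from Theorem \ref{thm:main}. The next result shows that this is possible for many vorticities, but not for all.

\begin{theorem}[Wave breaking]\label{thm:break}
\textup{(a)} Alternative \textup{(IV)} does not occur if
\begin{equation}\label{taylor}
1+\omega(p)\,a(p;s_+)\ge0\quad\text{for all } p\in[0,1].
\end{equation}
This holds if $\omega\ge0$, and also for every constant $\omega$ when $r<d_0$.

\textup{(b)} Let $0<\beta\le1$ and $r\ge6$. There is $b_0=b_0(\beta,r)$ with the following property. Suppose that $b\ge b_0$ and
\begin{equation}\label{jet}
\omega\le0,\qquad\omega(0)=0,\qquad\int_0^1\omega\,dp=-\beta,\qquad\omega=-b\ \text{ on }\Big[1-\frac{3\beta}{4b},1\Big].
\end{equation}
Then $R_c<r<d_0=\infty$, and \textup{(IV)} is the only alternative that occurs. Every limiting wave of the curve is periodic, is of class $C^{3,\gamma}$, has a vertical tangent, and has no stagnation points in $\overline D$. In particular, $\max|\eta'|\to\infty$ as $t\to\infty$.
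\end{theorem}

Part (a) rests on a known pressure estimate (compare \cite{V08,SS}), combined with \eqref{corner}. Part (b) lies within the range $r<d_0$ of \cite{KL}. It also shows that smallness of the adverse vorticity in $L^1$ does not prevent breaking. We do not claim that \eqref{taylor} is necessary. In particular, we leave open whether (IV) can occur for constant adverse vorticity and $r\ge d_0$ in the cases covered neither by \eqref{taylor} nor by \cite{LW}.

\begin{theorem}[Existence of highest waves]\label{thm:fav}
Let $\omega\in C^{1,\gamma}([0,1])$ be non-negative.

\textup{(a)} There is $r_\star<R_0$ such that only alternative \textup{(I)} occurs for $r\in(r_\star,R_0)$.

\textup{(b)} For every $\Lambda\in(0,\infty)$ there is a highest Stokes wave of period $\Lambda$, and there is a highest solitary wave. Each of these waves has an even graph profile with $\eta'<0$ on $(0,\Lambda/2)$, where $\Lambda=\infty$ in the solitary case. It is regular away from its crests and satisfies $\hat\eta=r$ and \eqref{corner}.
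\end{theorem}

The strict inequality $r_\star<R_0$ was left open in \cite{KL} for large positive vorticity.

\section{Preliminaries}

In Sections \ref{s:vel}--\ref{s:length} we consider Stokes waves. Unless stated otherwise, the positive constants $c$ and $C$ depend only on $\omega$ and on an upper bound for $r$. Arc length is denoted by $d\ell$.

\subsection{Bounds for the velocity field}\label{s:vel}

Write $\nabla\psi=q(\sin\theta,\cos\theta)$ with $q>0$ and $|\theta|<\pi/2$, and put
\[
V=1-\psi,\qquad E=\tfrac12q^2+\Omega(\psi)-\Omega(1),\qquad P=r-y-E.
\]
Thus $P$ is the pressure, and $P=0$ on $\Sigma$. Since $q^2\nabla\theta=\psi_y\nabla\psi_x-\psi_x\nabla\psi_y$, equation \eqref{sys:a} gives
\begin{equation}\label{CR}
E_x=q^2\theta_y,\qquad E_y=-q^2\theta_x.
\end{equation}
Consequently
\begin{gather}
\dv(q^2\nabla\theta)=0,\qquad\dv(q^{-2}\nabla E)=0,\label{div}\\
\Delta E=2q^{-2}\,\nabla E\cdot(\nabla E-\omega\nabla\psi)=-2\det D^2\psi.\label{lapE}
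\end{gather}
On the bottom $\theta=E_y=0$. On $\Sigma$ we use the normal $n=(\sin\theta,\cos\theta)$ and the tangent $\tau=(\cos\theta,-\sin\theta)$. There $E=\frac12q^2=r-y$, so \eqref{CR} yields
\begin{equation}\label{bc}
q^2\theta_n=\sin\theta,\qquad P_n=q^2\theta_\tau-\cos\theta,\qquad(\psi_y)_\tau=-q^{-1}P_n\sin\theta.
\end{equation}
The function $\theta$ vanishes on the vertical sides of $D^+$ and is positive between the endpoints of $\Sigma^+$. By the maximum principle $\theta>0$ in $D^+$. Multiplying the first equation in \eqref{div} by $\theta$, we get
\begin{equation}\label{energy}
\int_{D^+}q^2|\nabla\theta|^2=\int_{\Sigma^+}\theta\sin\theta\,d\ell\le\frac\pi2(\hat\eta-\check\eta).
\end{equation}

\begin{lemma}\label{l:bounds}
Every Stokes wave satisfies $q\le C$, $\check\eta\ge c$ and
\begin{align}
r-\hat\eta\le E&\le r-\check\eta&&\text{in } D,\label{Ebound}\\
q^2&\le C(r-y)&&\text{in } D,\label{bern}\\
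\hat\eta-y&\le Cx&&\text{on }\Sigma^+.\label{cone}
\end{align}
If $r<R_0$ and \eqref{taylor} holds, then $\psi_y$ is non-decreasing along $\Sigma^+$ from crest to trough.
\end{lemma}

\begin{proof}
Inequality \eqref{Ebound} follows from \eqref{div}, the maximum principle and the Hopf lemma at the bottom. It gives $q\le C$, and then $1=\int_0^{\eta}\psi_y\,dy\le C\eta$.

Following \cite{V08,V09,KL}, let $f=-P-KV$ with a constant $K\ge0$. At an interior critical point of $f$ we have $\nabla E=-K\nabla\psi-(0,1)$, and \eqref{lapE} gives
\begin{equation}\label{sperb}
\Delta f=K(2K+\omega)+2q^{-2}\big(1+(2K+\omega)\psi_y\big).
\end{equation}
For $2K=\max|\omega|$ this is positive. On the bottom $f_y=1+K\psi_y>0$. Hence the maximum of $f$ is attained on $\Sigma$, and $f\le0$. Thus $\frac12q^2\le r-y+CV$. Since $V\le C(\eta-y)$, we obtain \eqref{bern}.

Suppose that \eqref{taylor} holds. By \eqref{depths} and the strong maximum principle, $E<r-d_-$ in $D$, that is, $q<a(\psi;s_+)$. So \eqref{sperb} is positive for $K=0$. Therefore $P\ge0$ in $D$ and $P_n\le0$ on $\Sigma$, and the last formula in \eqref{bc} gives the monotonicity of $\psi_y$.

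Finally, let $(x_1,y_1)\in\Sigma^+$. Integrating \eqref{sys:a} over $A=D^+\cap\{y>y_1\}$ and using \eqref{bern}, we find
\[
\int_{\Sigma^+\cap\{y>y_1\}}q\,d\ell=\int_0^{x_1}\psi_y(x,y_1)\,dx-\int_A\omega\le Cx_1\sqrt{r-y_1}.
\]
The left-hand side is at least $\int_{y_1}^{\hat\eta}\sqrt{2(r-y)}\,dy\ge\frac12(\hat\eta-y_1)\sqrt{r-y_1}$. This proves \eqref{cone}.
\end{proof}

The following inequality is a lower bound for the velocity. It is the source of all our non-degeneracy statements.

\begin{lemma}\label{l:picone}
If $\zeta$ is Lipschitz and vanishes on the bottom and on the vertical sides of $D^+$, then
\begin{equation}\label{picone}
\frac2\pi\int_{\Sigma^+}\zeta^2\,dx\le\int_{\Sigma^+}\frac{\sin\theta}{\theta}\,\zeta^2\,d\ell\le\int_{D^+}q^2|\nabla\zeta|^2.
\end{equation}
\end{lemma}

\begin{proof}
By density we may assume that $\zeta$ vanishes near these three sides. Multiply the first equation in \eqref{div} by $\zeta^2/\theta$ and use \eqref{bc}. The middle term in \eqref{picone} then equals
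\[
\int_{D^+}q^2\,\nabla\theta\cdot\nabla\frac{\zeta^2}\theta=\int_{D^+}q^2\Big(|\nabla\zeta|^2-\Big|\nabla\zeta-\frac\zeta\theta\nabla\theta\Big|^2\Big).\qedhere
\]
\end{proof}

We will also use the flow force $\int_0^\eta(P+\psi_y^2)\,dy$, which is independent of $x$. Below a crest the integrand is at least $r-y+\Omega(1)-\Omega(\psi)$. Below a trough it is at most $r-y+\psi_y^2$, because $E\ge0$. As $\int_0^\eta\psi_y\,dy=1$, this gives
\begin{equation}\label{force}
\int_0^{\hat\eta}\big(r-y+\Omega(1)-\Omega(\psi(0,y))\big)\,dy\le r\check\eta-\tfrac12\check\eta^2+\max q.
\end{equation}

\subsection{Estimates at the boundary}\label{s:bdry}

In this subsection $\Lambda\ge\Lambda_0>0$, and constants may also depend on $\Lambda_0$. We will use the Courant--Lebesgue lemma: for concentric discs $B_\rho$ and $0<\rho_1<\rho_2$ there is $\sigma\in(\rho_1,\rho_2)$ such that
\begin{equation}\label{CL}
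\Big(\int_{D\cap\partial B_\sigma}|\nabla E|\,d\ell\Big)^2\le\frac{2\pi}{\log(\rho_2/\rho_1)}\int_{D\cap B_{\rho_2}}|\nabla E|^2.
\end{equation}
This follows from the Cauchy--Schwarz inequality in polar coordinates, and it also holds with $D^+$ in place of $D$.

\begin{proposition}\label{p:curv}
The curvature of the surface satisfies $|\theta_\tau|\le C/(r-y)$.
\end{proposition}

\begin{proof}
Fix $X_0=(x_0,y_0)\in\Sigma$ and put $\delta=r-y_0$. All discs are centred at $X_0$. Choose $c\le1/2$ so small that $\rho=c\delta$ is less than $\Lambda/2$ and $\check\eta$. The disc $B_\rho$ meets at most three monotone arcs of $\Sigma$, so $\int_{\Sigma\cap B_\rho}|\sin\theta|\,d\ell\le6\rho$. Also $q^2\le C\delta$ in $D\cap B_\rho$, by \eqref{bern}. Let $\zeta$ be a standard cut-off function for $B_{\rho/2}$ in $B_\rho$. Testing \eqref{div} with $\zeta^2\theta$, we obtain
\[
\int_D\zeta^2q^2|\nabla\theta|^2\le2\int_\Sigma\zeta^2\theta\sin\theta\,d\ell+4\int_Dq^2\theta^2|\nabla\zeta|^2\le C\delta.
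\]
By \eqref{CR} it follows that $\int_{D\cap B_{\rho/2}}|\nabla E|^2\le C\delta^2$.

Apply \eqref{CL} with $\rho_1=\kappa\delta$ and $\rho_2=\sqrt\kappa\,\delta$, where $\kappa$ is small. Every arc of $D\cap\partial B_\sigma$ ends on $\Sigma$, where $E=r-y$. Hence
\[
|E-\delta|\le\sqrt\kappa\,\delta+C\delta|\log\kappa|^{-1/2}
\]
on the boundary of $D\cap B_\sigma$, and so inside it by the maximum principle. Moreover, $|\Omega(\psi)-\Omega(1)|\le C\kappa\delta$ in $N=D\cap B_{\kappa\delta}$. Thus we can fix $\kappa$, independent of the wave and of $X_0$, so that
\[
\delta\le q^2\le3\delta,\qquad|P|\le\delta\quad\text{in } N.
\]

Now divide lengths, $E$ and $P$ by $\delta$, and $V$ by $\delta^{3/2}$. This leaves $\nabla P$ unchanged and replaces $\omega$ by $\sqrt\delta\,\omega$, which is bounded. So we may assume that $\delta=1$. Then $V\le C$ in $N$, and \eqref{lapE} gives $|\Delta P|\le C_1(1+|\nabla P|^2)$. The functions $f_\pm=e^{\pm C_1P}-1$ vanish on $\Sigma$ and satisfy $f_\pm\le e^{C_1}$ and $\Delta f_\pm\ge-C$ in $N$. With $K=1+\max|\omega|$ we have
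\[
\Delta(1-e^{-KV})=Ke^{-KV}(\omega-Kq^2)\le-c\quad\text{in } N.
\]
For a sufficiently large constant $A$ the maximum principle therefore gives
\[
f_\pm\le A(1-e^{-KV})+e^{C_1}\kappa^{-2}|X-X_0|^2\quad\text{in } N.
\]
Both sides vanish at $X_0$, so $|P_n(X_0)|\le C$. The second formula in \eqref{bc} completes the proof.
\end{proof}

\begin{proposition}\label{p:reg}
For every $\delta>0$ there are $\rho>0$ and $C$, depending also on $\delta$, with the following property. If $X_0=(x_0,y_0)\in\Sigma$ and $r-y_0\ge\delta$, then $\Sigma\cap B_\rho(X_0)$ is a graph over the tangent at $X_0$. The $C^{3,\gamma}$ norms of this graph and of $\psi$ in $D\cap B_\rho(X_0)$ do not exceed $C$.
\end{proposition}

\begin{proof}
Let $X_0\in\Sigma^+$ and let $\rho$ be small. We claim that every $X\in\Sigma\cap B_\rho(X_0)$ is joined to $X_0$ by an arc of $\Sigma$ of length at most $C\rho$. For $X\in\Sigma^+$ this follows from monotonicity, and for $X$ on the other side of the crest it follows from \eqref{cone}. If $X$ is on the other side of the trough, then both points are within distance $\rho$ of the line $x=\Lambda/2$. By Proposition \ref{p:curv} we have $|\theta|\le\pi/4$ on the part of $\Sigma^+$ within arc length $c\delta$ of the trough. The claim follows in this case as well, provided $\rho$ is much smaller than $\delta$.

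Together with Proposition \ref{p:curv}, the claim shows that near $X_0$ the surface is a single graph with bounded $C^{1,1}$ norm. We now apply local estimates for the Dirichlet problem \cite{GT} in shrinking discs. First, $\psi$ is bounded in $W^{2,m}$ for every finite $m$. Since $\Delta P=2\det D^2\psi$ and $P=0$ on $\Sigma$, the same is true for $P$. Then \eqref{bc} bounds the curvature in $C^\gamma$. The Schauder estimates now bound $\psi$ and $P$ in $C^{2,\gamma}$. Using \eqref{bc} again, we bound $\Sigma$ in $C^{3,\gamma}$, and finally $\psi$ in $C^{3,\gamma}$.
\end{proof}

\subsection{A lower bound for the wavelength}\label{s:length}

The next statement is due to Kozlov and Lokharu \cite[Theorem 3.4]{KL}, who work under the standing assumption $r<d_0$. We include a short proof for the whole range.

\begin{proposition}\label{p:length}
For fixed $r\in(R_c,R_0)$ the periods of Stokes waves are bounded away from zero.
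\end{proposition}

\begin{proof}
Suppose that $\Lambda_j\to0$. By \eqref{cone} and \eqref{Ebound} we may assume that $\eta_j\to d$ and $E_j\to r-d$ uniformly. A subsequence of $\psi_j$ converges to a function $U(y)$ as in \eqref{degstream}, with $\frac12U'^2+\Omega(U)-\Omega(1)=r-d$. If $d=r$, then $s^2=2\Omega(1)\le s_0^2$. Hence $s=s_0$ and $r=R_0$, which is excluded. So $d<r$.

We drop the index $j$ and put $T=D^+\cap\{y>\check\eta-\Lambda\}$. Since $V\le C\Lambda$ in $T$, we have $q^2\ge r-d$ there for large $j$. Every point of $T$ is joined within $T$ by a horizontal segment to the line $x=0$, where $\theta=0$. Integration along horizontal and vertical segments gives
\[
\int_{\Sigma^+}\theta^2\,|dy|\le\frac\Lambda2\int_T\theta_x^2,\qquad
\int_T\theta^2\le\frac{\Lambda^2}4\int_T\theta_x^2,\qquad
\int_{\Sigma^+}\theta^2\,dx\le\frac2\Lambda\int_T\theta^2+2\Lambda\int_T\theta_y^2.
\]
By \eqref{energy} we conclude that
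\[
(r-d)\int_T|\nabla\theta|^2\le\int_{\Sigma^+}\theta^2\,d\ell\le2\Lambda\int_T|\nabla\theta|^2,
\]
which is impossible for small $\Lambda$.
\end{proof}

\subsection{Global bifurcation theory}

We use analytic global bifurcation in a cone \cite[Theorems 9.1.1 and 9.2.2]{BT}, with the formulation of the alternatives given in \cite[Theorem 6]{CSV}; compare \cite[Theorem 3.5]{KL}.

Let $\mathcal X,\mathcal Y$ be Banach spaces, let $I$ be an open interval, and let $\OO\subset\mathcal X\times I$ be an open set containing $\{0\}\times I$. Let $\F:\OO\to\mathcal Y$ be real analytic, with $\F(0,\lambda)=0$ for all $\lambda$, and let $\mathcal Z$ be its zero set. Let $\K\subset\mathcal X$ be closed and invariant under multiplication by non-negative numbers. Assume the following.
\begin{itemize}
\item[(A)] The operator $\partial_w\F$ is Fredholm of index zero on $\mathcal Z$. The set $\OO$ is exhausted by closed bounded sets $\OO_j$, each of which has compact intersection with $\mathcal Z$.
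\item[(B)] The kernel of $\partial_w\F(0,\lambda_*)$ is spanned by some $w_*\ne0$, and $\partial^2_{w\lambda}\F(0,\lambda_*)w_*$ is not in its range.
\item[(C)] The half of the local bifurcating branch that has direction $w_*$ lies in $\K\times I$. The zeros with $w\in\K\setminus\{0\}$ form an open subset of $\mathcal Z$. A non-zero element of $\K$ lies in the kernel of $\partial_w\F(0,\lambda)$ only if $\lambda=\lambda_*$ and it is a positive multiple of $w_*$.
\end{itemize}

\begin{theorem}\label{thm:global}
Under these assumptions the half-branch extends to a continuous curve $(w(t),\lambda(t))\in\mathcal Z$, $t\ge0$, with $w(t)\in\K\setminus\{0\}$ for $t>0$. The curve has local analytic reparametrizations, and for each $j$ it lies outside $\OO_j$ for all large $t$.
\end{theorem}

In \cite{BT} one has $I=\R$, and $\lambda$ is assumed to be non-constant on the local branch. Both can be arranged by reparametrizing $I$ and adding to $\lambda$ a suitable linear functional of $w$.

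\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:stokes}}

\subsection{Passage to the limit}

For a limiting wave let $B_\rho$ be the disc centred at the crest $(0,\hat\eta)$, and put $D_\rho=D\cap B_\rho$ and $\Gamma_\rho=D\cap\partial B_\rho$.

\begin{proposition}\label{p:limit}
Every sequence of Stokes waves with bounded $r_j$ and $\inf\Lambda_j>0$ has a convergent subsequence. The limiting wave has the following properties.
\begin{itemize}
\item[(a)] Only the crests can lie on the line $y=r$. Below this line $\Sigma$ and $\psi$ are locally of class $C^{3,\gamma}$, and the convergence holds locally in $C^3$ up to the boundary. The function $\psi\in C^1(\overline D)$ solves \eqref{sys}, and $\psi_y>0$ in $D$.
\item[(b)] Unless the wave is a stream, $\theta>0$ on $\Sigma^+$ except at its endpoints, and $\psi_y(x,0)$ is strictly increasing on $[0,\Lambda/2)$.
\item[(c)] If $\hat\eta=r$, then $\max_{\overline{D_\rho}}V\ge c\rho^{3/2}$ for small $\rho$, and \eqref{corner} holds.
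\item[(d)] If $\Lambda=\infty$, the wave tends as $|x|\to\infty$ to a stream $U(\cdot\,;s)$ with $R(s)=r$ and $s\ge s_c$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) The subsequence exists by Lemma \ref{l:bounds} and the Arzel\`a--Ascoli theorem. Regularity and smooth convergence below the line $y=r$ follow from Proposition \ref{p:reg}, together with the standard estimates in the interior and at the bottom. The bounds of Lemma \ref{l:bounds} and Propositions \ref{p:curv} and \ref{p:reg} persist in the limit. In particular, \eqref{bern} gives $\psi\in C^1(\overline D)$. The function $\psi_y$ is a non-negative, non-zero solution of $\Delta f+\omega'(\psi)f=0$, so it is positive in $D$.

Let $M$ be the constant in \eqref{cone}. Fix $\chi\in C_c^\infty(\{x>0\})$ equal to $1$ on $[1,2]\times[-2M-1,1]$, and put $\zeta=\chi(x/\rho,(y-\hat\eta)/\rho)$ with $\rho$ small. For large $j$ we have $\zeta=1$ on the part of $\Sigma_j^+$ over $[\rho,2\rho]$. Apply \eqref{picone} to the $j$th wave and pass to the limit by dominated convergence. This gives $\rho\le C\rho^{-2}\int_{D_{C\rho}}q^2$. Thus
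\begin{equation}\label{nondeg}
\int_{D_\rho}q^2\ge c\rho^3\quad\text{for all small }\rho.
\end{equation}

Suppose that a point of $\Sigma^+$ other than the crest has height $r$. By monotonicity and symmetry, $D_\rho$ is then a half-disc for small $\rho$. The function $V$ is of class $C^2$ up to its flat side, where $\nabla V=0$ by \eqref{bern}. Hence $q\le C\rho$ in $D_\rho$, contrary to \eqref{nondeg}.

(b) If the wave is not a stream, the strong maximum principle gives $\psi_x>0$ in $D^+$. The Hopf lemma then gives $\psi_{xy}>0$ on the bottom of $D^+$. If $\theta$ vanished at an inner point of $\Sigma^+$, the Hopf lemma would give $\theta_n<0$ there, contrary to \eqref{bc}.

(c) Move the origin to the crest. Then $q^2=-2y$ on $\Sigma$, and by \eqref{bern} we have $q\le C|X|^{1/2}$ and $V\le C|X|^{3/2}$. Since $\Delta V=\omega$ is bounded,
\begin{equation}\label{id1}
\int_{D_\rho}q^2=\int_{\Gamma_\rho}VV_\rho\,d\ell+O(\rho^{7/2}),
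\end{equation}
where $V_\rho$ is the radial derivative. Together with \eqref{nondeg}, this gives $\max_{\overline{D_\rho}}V\ge c\rho^{3/2}$.

We now use the monotonicity formula of Varvaruca and Weiss \cite{VW}, whose derivation is short in our setting. The vector field $(q^2-2y)X-2(X\cdot\nabla V)\nabla V$ is tangent to $\Sigma$, and its divergence is $-6y-2\omega\,X\cdot\nabla V$. Hence
\begin{equation}\label{id2}
\rho\int_{\Gamma_\rho}(q^2-2y-2V_\rho^2)\,d\ell=-6\int_{D_\rho}y+O(\rho^{7/2}).
\end{equation}
By \eqref{id1} and \eqref{id2}, the bounded function
\[
W(\rho)=\rho^{-3}\int_{D_\rho}(q^2-2y)-\tfrac32\rho^{-4}\int_{\Gamma_\rho}V^2\,d\ell
\]
satisfies
\[
W'(\rho)=2\rho^{-3}\int_{\Gamma_\rho}\Big(V_\rho-\frac{3V}{2\rho}\Big)^2d\ell+O(\rho^{-1/2}).
\]
Therefore $|X|^{-5}(X\cdot\nabla V-\frac32V)^2$ is integrable near the origin.

Let $\varepsilon_j\to0$. Along a subsequence, the functions $\varepsilon_j^{-3/2}V(\varepsilon_jX)$ converge locally uniformly to some $V_0\ge0$, and the arcs $\varepsilon_j^{-1}\Sigma^+$ converge to a monotone curve. The integrability just proved shows that $V_0$ is homogeneous of degree $3/2$, and the lower bound for $\max V$ shows that $V_0\ne0$. Let $D_0$ be the connected symmetric region below the limiting curve and its mirror image. Then $V_0$ is harmonic in $D_0$ and vanishes outside it. By the strong maximum principle $D_0=\{V_0>0\}$. Thus $D_0$ is a sector, and the degree of $V_0$ forces its opening to be $2\pi/3$.

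So the rescaled arcs converge to the ray $y=-x/\sqrt3$, $x\ge0$. By Proposition \ref{p:curv} their curvatures are at most $C/|y|$, so the convergence holds in $C^1$ away from the origin. Since the sequence $\varepsilon_j$ was arbitrary, $\theta\to\pi/6$ along $\Sigma^+$ at the crest. This is \eqref{corner}.

(d) By (a), the height of $\Sigma^+$ decreases to some $d\in(0,r)$. The function $\psi$ is monotone in $x>0$, and the estimates of Proposition \ref{p:reg} are uniform. Hence the translates of the wave converge, in $C^2$ up to the boundary, to a function $U(y)$ as in \eqref{degstream} with $R(s)=r$. In particular, $\theta\to0$ on the surface.

We pass to the limit in the second inequality in \eqref{picone}, first in $j$ and then along the translates. This gives
\[
\int_\R\zeta^2(x,d)\,dx\le\int_\R\int_0^dU'^2|\nabla\zeta|^2\,dy\,dx
\]
for Lipschitz $\zeta$ with compact support in $\{y>0\}$. Take $\zeta=\chi(\varepsilon x)\varphi(y)$, with $\chi\in C_c^\infty(\R)$, and let $\varepsilon\to0$. We get $\varphi(d)^2\le\int_0^dU'^2\varphi'^2\,dy$. Now choose $\varphi'=U'^{-2}$ on $(y_1,d)$ and $\varphi=0$ below $y_1$, and let $y_1\to0$. The result is
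\[
\int_0^1a^{-3}\,dp=\int_0^dU'^{-2}\,dy\le1,
\]
that is, $s\ge s_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stokes}]
We first check that $\theta>0$ in $D^+$. Test \eqref{div} in $D^+$ with $\zeta^2\min(\theta,0)$, where $\zeta$ vanishes within distance $\rho$ of the crest, equals $1$ beyond distance $2\rho$, and satisfies $|\nabla\zeta|\le C/\rho$. Since $\theta$ is bounded and $q\to0$ at the crest, we obtain
\[
\int_{D^+\cap\{\theta<0\}}\zeta^2q^2|\nabla\theta|^2\le C\int_{D^+}q^2|\nabla\zeta|^2\to0\quad\text{as }\rho\to0.
\]
So $\theta\ge0$, and the strong maximum principle gives $\theta>0$.

The proofs of \eqref{Ebound}--\eqref{cone} use only the continuity of $\nabla\psi$ at the crest. The proofs of Lemma \ref{l:picone} and Propositions \ref{p:curv} and \ref{p:reg} use only these bounds and the regularity away from the crests. Hence the proof of parts (a) and (c) of Proposition \ref{p:limit} applies to the constant sequence.
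\end{proof}

\subsection{Dispersion equation and global curves}\label{s:curves}

We construct two kinds of curves at once. The second kind is needed only for Theorem \ref{thm:fav}. In \eqref{sys:h} put $r=R(s)$ and $h=H(\cdot\,;s)+w$, and choose the parameter $\lambda$ in one of two ways:
\begin{itemize}
\item[(R)] $s\in(s_0,s_c)$ is fixed, and $\lambda=k\in I=(0,\infty)$;
\item[(L)] $\omega\ge0$, $k>0$ is fixed, and $\lambda=s\in I=(s_0,s_c)$.
\end{itemize}
Let $\mathcal X$ be the space of even $2\pi$-periodic functions $w\in C^{2,\gamma}(\R\times[0,1])$ that vanish on $p=0$. The first two equations in \eqref{sys:h} define an analytic map $\F$ from $\OO=\{h_p>0\}$ into the corresponding subspace of $C^{\gamma}\times C^{1,\gamma}$. Let $\OO_j$ be given by $\|w\|\le j$, $h_p\ge1/j$ and $\lambda\in I_j$, where the compact intervals $I_j$ exhaust $I$. On $\OO_j$ the problem is uniformly elliptic and oblique, and (A) follows from Schauder theory; see \cite[Section 4]{CS}.

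The kernel of $\partial_w\F(0,\lambda)$ is described by
\[
(a^3w_p)_p+k^2aw_{\xi\xi}=0,\qquad a^3w_p=w\ \text{ on } p=1.
\]
For $\kappa\ge0$ put
\[
\nu(s,\kappa)=\min\Big\{\int_0^1(a^3\varphi'^2+\kappa^2a\varphi^2)\,dp:\ \varphi(0)=0,\ \varphi(1)=1\Big\}.
\]
The kernel contains a mode $\varphi(p)\cos n\xi$ exactly when $\nu(s,nk)=1$. Both partial derivatives of $\nu$ are positive for $\kappa>0$. Furthermore, $\nu(s,0)=(\int_0^1a^{-3}dp)^{-1}$ is less than $1$ for $s<s_c$ and equals $1$ for $s=s_c$, while $\nu\to\infty$ as $\kappa\to\infty$.

If $\omega\ge0$, then $a(p;s_0)^2\le C(1-p)$. Taking $\varphi$ linear on a short interval $[1-\varepsilon,1]$ and zero elsewhere, we see that $\nu(s,k)\to0$ as $s\to s_0$.

Thus in both cases there is a unique $\lambda_*\in I$ with $\nu(s,k)=1$. At $\lambda_*$ the kernel is spanned by $w_*=\varphi\cos\xi$, where $\varphi>0$ on $(0,1]$ is the minimizer. The linearized problem is symmetric, so the transversality condition in (B) amounts to $\partial_\lambda\nu\ne0$. This proves (B).

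To verify (C) we take
\[
\K=\{w\in\mathcal X:\ w_\xi\le0\text{ for } 0\le\xi\le\pi,\ \ w(0,1)\ge0\}.
\]
The condition on the kernels is clear. For any zero of $\F$, let $\mu_1<\mu_2$ be the first two eigenvalues of the Steklov problem
\[
\dv(q^2\nabla\zeta)=0\ \text{ in } D^+,\qquad q^2\zeta_n=\mu\frac{\sin\theta}{\theta}\zeta\ \text{ on }\Sigma^+,\qquad\zeta=0\ \text{ on }\partial D^+\setminus\Sigma^+.
\]
By the min-max principle in the variables $(\xi,p)$, they depend continuously on $(h,k)$. For a stream, $\mu_n=\nu(s,nk)$. For any other solution, \eqref{div} and \eqref{bc} show that $\theta$ is an eigenfunction with eigenvalue $1$. It has one sign exactly when $\mu_1=1$, and then it does not vanish in $D^+$ or between the endpoints of $\Sigma^+$.

The supercritical stream has $w(0,1)=d_--d_+<0$, whereas a Stokes wave has $w(0,1)>0$ by \eqref{depths}. Hence the zeros with $w\in\K\setminus\{0\}$ are exactly the Stokes waves. They are the solutions with $\mu_2>1$ and $h(0,1)>h(\pi,1)$. These two conditions are open, and they hold on the local half-branch. This proves (C).

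Theorem \ref{thm:global} now gives a curve which for $t>0$ consists of Stokes waves with $\mu_1=1$. Since $h_p\ge1/\max q$ is bounded below when $r$ is bounded, the curve has the following property:
\begin{equation}\label{escape}
\begin{gathered}
\text{there is no sequence } t_j\to\infty\text{ along which } h\text{ is bounded in } C^{2,\gamma}\\
\text{and }\lambda\text{ stays in a compact subset of } I.
\end{gathered}
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Take the curve of type (R) with $s=s_-$. It has properties (i)--(iii). Let $t_j\to\infty$. By Propositions \ref{p:length} and \ref{p:limit}, a subsequence converges to a limiting wave with the stated regularity, and \eqref{corner} holds if $\hat\eta=r$. If $\Lambda=\infty$, the wave tends to the supercritical stream by Proposition \ref{p:limit}(d).

Suppose that the limiting wave is regular and $\Lambda<\infty$. Then $\psi_y$ has a uniform positive lower bound along the subsequence, and $h(t_j)$ is bounded in $C^{2,\gamma}$ by Proposition \ref{p:reg}. This contradicts \eqref{escape}. So a regular limiting wave has $\Lambda=\infty$.

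If the limiting wave were a stream, then \eqref{degstream} and $r<R_0$ would make it regular. Then $\Lambda=\infty$ and its depth would be $d_-$. This is impossible, since $\hat\eta\ge d_+$ by \eqref{depths}.

We have shown that (II) holds if the wave is regular. If $\hat\eta=r$, we have (I) or (III). In the remaining case $\hat\eta<r$ and $\psi_y$ vanishes at a boundary point of $D$. If this point is on $\Sigma$, then $q>0$ and $\cos\theta=0$ there, which is (IV). If it is on the bottom, it lies below a crest by Proposition \ref{p:limit}(b), which is (V). Finally, if $r<d_0$, then \eqref{compare} gives $\psi_y(x,0)\ge s>0$, where $d(s)=r$. So (V) requires $r\ge d_0$. \qed

\section{Proof of Theorem \ref{thm:break}}

\subsection{Absence of breaking}

Assume \eqref{taylor}. By Lemma \ref{l:bounds}, $\psi_y$ is non-decreasing along $\Sigma^+$, and this persists in the limit. If $\hat\eta<r$, then $\psi_y>0$ at the crest. If $\hat\eta=r$, then by \eqref{corner} we have $\psi_y=q\cos\theta>0$ at all other points of $\Sigma^+$ near the crest. In both cases $\psi_y>0$ on $\Sigma\cap\{y<r\}$, so (IV) does not occur.

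Condition \eqref{taylor} is obvious for $\omega\ge0$. Let $\omega=-b<0$ be constant, so that $d_0^2=2/b$. Put $u=a(1;s_+)=\max a(\cdot\,;s_+)$. Then $1=ud_--\frac12bd_-^2<ud_-$ and $r=\frac12u^2+d_-$. If \eqref{taylor} fails, then $bu>1$ and
\[
d_0^2=\frac2b<2u<2u^2d_-\le r^2.
\]
Hence \eqref{taylor} holds for $r<d_0$. This proves part (a).

\subsection{A thin shear layer}

Assume \eqref{jet}. The idea is that the pressure has a modulus of continuity at the crest which does not depend on $b$. If the crest rose too high, the shear layer would have to turn around inside a very narrow spike, and the pressure could not supply the necessary force.

\begin{lemma}\label{l:gap}
If $b\ge b_0(\beta,r)$, there is no Stokes wave with $\hat\eta=r-\beta/2$.
\end{lemma}

\begin{proof}
Suppose that such a wave exists. Since $\Omega(\psi)\ge\Omega(1)$, we have $q^2\le2E\le2r$. On the bottom $E\ge\beta$, so \eqref{Ebound} gives $r-\check\eta\ge\beta$, and hence $\hat\eta-\check\eta\ge\beta/2$. By \eqref{CR} and \eqref{energy},
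\[
\int_{D^+}|\nabla E|^2\le\pi r^2.
\]

Put $\varepsilon=\beta/2000$ and consider discs centred at the crest. For $\sigma<\beta/2$ the set $D^+\cap\partial B_\sigma$ is a single arc from the line $x=0$ to $\Sigma^+$. Apply \eqref{CL} in $D^+$ with $\rho_2=\varepsilon/2$ and with $\rho_1=\rho$ so small that the right-hand side is at most $\varepsilon^2/4$. The radius $\rho$ depends only on $\beta$ and $r$. The maximum principle in the union of $D^+\cap B_\sigma$ and its mirror image gives
\begin{equation}\label{flatE}
|E-\beta/2|\le\varepsilon,\qquad|P|\le2\varepsilon\qquad\text{in } N=D^+\cap B_\rho.
\end{equation}
In particular, $\Omega(\psi)-\Omega(1)\le E<3\beta/4$ in $N$. By \eqref{jet} this implies
\[
\Delta\psi=b,\qquad\tfrac12q^2=E-bV\le\beta\qquad\text{in } N.
\]

Put $L=\sqrt\beta/b$, and choose $b_0$ so that $13L<\rho$. Let $(x_1,y_1)$ be the point of $\Sigma^+$ with $y_1=\hat\eta-L$. If $x_1\ge6L$, then $N$ contains the square $(0,6L)\times(y_1-6L,y_1)$. Integrating $\Delta\psi=b$ over this square gives $36bL^2\le24L\sqrt{2\beta}$, that is, $36\le24\sqrt2$, which is false. Hence $x_1<6L$.

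On the line $x=0$ we have $\frac12\psi_y^2\ge\beta/2-bV$ by \eqref{Ebound}. So $\psi_y\ge\sqrt{\beta/2}$ as long as $V\le\beta/(4b)$, and therefore
\begin{equation}\label{Vlow}
V(0,y_1)\ge\frac{\beta}{4b}.
\end{equation}

Finally, we use the balance of vertical momentum. By \eqref{CR}, the vector field $(-\psi_x\psi_y,\,P+\psi_x^2)$ has divergence $-1$. It is tangent to $\Sigma$ and to the line $x=0$. Integration over $D^+\cap\{y>y_1\}$ gives
\[
\int_0^{x_1}(P+\psi_x^2)(x,y_1)\,dx=|D^+\cap\{y>y_1\}|\le x_1L\le\varepsilon x_1.
\]
By \eqref{flatE} we get $\int_0^{x_1}\psi_x^2\,dx\le3\varepsilon x_1$. Hence
\[
V(0,y_1)=\int_0^{x_1}\psi_x(x,y_1)\,dx\le x_1\sqrt{3\varepsilon}<6\sqrt{\frac3{2000}}\;\frac\beta b<\frac\beta{4b}.
\]
This contradicts \eqref{Vlow}.
\end{proof}

We can now prove part (b). We have $s_0=0$ and $|\Omega(p)|\le Cp^2$, so $d_0=R_0=\infty$. Also $d(s)<1/s$, so $R(1)<5/2<r$. It follows that $r>R_c$ and $s_-<1<s_+$, whence
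\[
d_-<1,\qquad r-\beta-\tfrac12<d_+<r-\beta.
\]
The curve of Theorem \ref{thm:main} starts with $\hat\eta=d_+$. By continuity, Lemma \ref{l:gap} and \eqref{depths},
\[
r-\beta-\tfrac12<\hat\eta<r-\tfrac12\beta\quad\text{for all } t\ge0.
\]
This excludes (I) and (III). Alternative (V) is excluded because $r<d_0$.

Since $\Omega(1)-\Omega(\psi)\ge-\beta$ and $|r-\beta-\hat\eta|\le\frac12$, inequality \eqref{force} gives
\[
\tfrac12(r-1)^2-\tfrac18\le\int_0^{\hat\eta}(r-\beta-y)\,dy\le r\check\eta+\sqrt{2r}.
\]
For $r\ge6$ this forces $\check\eta>1$. So no limiting wave can tend to the stream of depth $d_-<1$. Thus $\Lambda<\infty$, and (II) is excluded as well.

Consequently every limiting wave satisfies (IV). It is of class $C^{3,\gamma}$ because $\hat\eta<r$. We have $q^2\ge\beta$ on $\Sigma$, and $\psi_y>0$ in $D$ and on the bottom, so there are no stagnation points. The surfaces converge in $C^1$, so $\max|\eta'|\to\infty$ along a subsequence of every sequence $t_j\to\infty$. Hence $\max|\eta'|\to\infty$ as $t\to\infty$. \qed

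\section{Proof of Theorem \ref{thm:fav}}

In this section $\omega\ge0$, so that $R_0=d_0$ and $s_0^2=2\Omega(1)$.

\begin{lemma}\label{l:rstar}
For every $\Lambda_0>0$ there is $r_\star\in(R_c,R_0)$ such that no Stokes wave has $\Lambda\ge\Lambda_0$ and $r_\star<r<R_0$.
\end{lemma}

\begin{proof}
Suppose first that $R_0<\infty$ and that there are Stokes waves with $\Lambda_j\ge\Lambda_0$ and $r_j\uparrow R_0$. By \eqref{depths} we have $\hat\eta_j\to d_0$, so a limiting wave satisfies $\hat\eta=r=d_0$. Define $s_j$ by $d(s_j)=\hat\eta_j$. Then $s_j\to s_0$ and $a(1;s_j)\to0$. By \eqref{compare} and Taylor's formula,
\[
1-\psi_j\le1-U(y;s_j)\le a(1;s_j)(\hat\eta_j-y)+C(\hat\eta_j-y)^2.
\]
In the limit $V\le C(r-y)^2$, which contradicts Proposition \ref{p:limit}(c).

Now let $R_0=\infty$. We must bound $r$ in terms of $\omega$ and $\Lambda_0$. By \eqref{force} and \eqref{Ebound},
\[
(r-\check\eta)^2\le(r-\hat\eta)^2+2\sqrt{2(r-\check\eta)+2\Omega(1)}.
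\]
Since $r-\hat\eta<r-d_+\le s_c^2/2$, the difference $r-\check\eta$ is bounded in terms of $\omega$ alone. It remains to bound $y_1=\check\eta-1$, which we may assume to be positive.

The function $m(y)=\int_0^{\Lambda/2}\psi(x,y)\,dx$ is concave on $[0,\check\eta]$, and $m(0)=0$. Hence $m'(y_1)\le\Lambda/(2y_1)$. Since $0\le V\le1$ and $\Delta V\ge0$, integration by parts gives
\[
\int_{D^+\cap\{y>y_1\}}q^2\le\int_0^{\Lambda/2}(V\psi_y)(x,y_1)\,dx\le\frac\Lambda{2y_1}.
\]
Now apply \eqref{picone} with $\zeta=\sin(kx)\min\{1,(y-y_1)_+\}$. We obtain
\[
\frac\Lambda{2\pi}\le(1+k^2)\frac\Lambda{2y_1}.
\]
Thus $y_1\le\pi(1+k^2)$, where $k\le2\pi/\Lambda_0$.
\end{proof}

To prove part (a), take $\Lambda_0=1$ in Lemma \ref{l:rstar}. For $r\in(r_\star,R_0)$ the periods along the curve are less than $1$, which excludes (II) and (III). Theorem \ref{thm:break}(a) excludes (IV), and $r<d_0$ excludes (V).

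For part (b), consider any convergent sequence of Stokes waves with $r_j<R_0$. By Lemma \ref{l:rstar} its limit has $r<d_0$, so $\psi_y>0$ on the bottom by \eqref{compare}. As in the proof of Theorem \ref{thm:break}(a), $\psi_y>0$ on $\Sigma\cap\{y<r\}$. Thus the limit is regular if $\hat\eta<r$. If $\hat\eta=r$, then by Proposition \ref{p:limit} it has all the properties listed in Theorem \ref{thm:fav}(b). So it suffices to find limits with $\hat\eta=r$.

Fix $\Lambda<\infty$ and take the curve of type (L) from Section \ref{s:curves}. By Lemma \ref{l:rstar}, $r$ is bounded along it and $s$ stays away from $s_0$. Choose $t_j\to\infty$ such that the waves converge, and suppose that the limit has $\hat\eta<r$. Then the limit is regular and $h(t_j)$ is bounded in $C^{2,\gamma}$. By \eqref{escape} we must have $s_j\to s_c$. So the limit is a regular periodic solution with $r=R_c$, and therefore it is the critical stream. For this stream
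\[
\mu_1=\nu(s_c,k)>\nu(s_c,0)=1.
\]
But $\mu_1=1$ along the curve and $\mu_1$ is continuous, which is a contradiction. Hence $\hat\eta=r$, and the limit is a highest Stokes wave of period $\Lambda$.

Finally, what we have just proved gives, for each integer $j\ge1$, a Stokes wave of period $j$ with $r_j<R_0$ and $r_j-\hat\eta_j<1/j$. The numbers $r_j$ are bounded by Lemma \ref{l:rstar}. A subsequence therefore converges to a limiting wave with $\Lambda=\infty$ and $\hat\eta=r$. By Proposition \ref{p:limit}(d) it tends at infinity to a stream of depth less than $r$. This is the required highest solitary wave. \qed

\end{document}
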